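\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{maintheorem*}{Main Theorem}

\newcommand{\p}{\mathbb{P}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\h}{\mathrm{ht}}
\newcommand{\res}{\upharpoonright}

\begin{document}

\title{Lindel\"of Spaces and the First Subtle Cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove in \textsf{ZFC} that every Hausdorff Lindel\"of space with points $G_\delta$ is smaller than the first subtle cardinal. This improves Arhangel'skii's bound of the first measurable cardinal. By forcing with labelled trees, we also show that the new bound is optimal: consistently with \textsf{GCH}, there are zero-dimensional such spaces of every successor cardinality below the first subtle cardinal.
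\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A topological space \emph{has points $G_\delta$} if each of its singletons is a countable intersection of open sets. After proving that first countable Hausdorff Lindel\"of spaces have size at most $2^\omega$, Arhangel'skii asked in 1969 how large a Hausdorff Lindel\"of space with points $G_\delta$ can be (\cite{arh}; see the surveys \cite{tall95}, \cite{tall03}). He showed that it is smaller than the first measurable cardinal. Juh\'asz showed that this bound is optimal for $T_1$ spaces (\cite{juhasz}). Shelah proved that the size of such a space is never weakly compact, which does not exclude larger sizes (\cite{shelah}). As far as we know, the first measurable cardinal has remained the best upper bound, even for regular spaces.

The examples in the literature are far smaller. Shelah forced a regular example of size $\omega_2$ together with \textsf{CH} (\cite{shelah}), and Gorelic forced one of size $2^{\omega_1}$, with $2^{\omega_1}$ as large as desired (\cite{gorelic}). Dow and Usuba derived examples from $\Diamond^*$, and from \textsf{CH} together with a Kurepa tree or $\Box(\omega_2)$ (\cite{dow}, \cite{usuba}). Knight used flat morasses to obtain size $\aleph_\omega$ consistently with \textsf{GCH} (\cite{knight}). In this article we close the gap between the examples and the upper bound.

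\begin{maintheorem*}
Let $\theta$ be a subtle cardinal.
\begin{enumerate}
\item Every Hausdorff Lindel\"of space with points $G_\delta$ has size less than $\theta$.
\item If $V = L$, then there is a forcing extension preserving cofinalities and \textsf{GCH} in which $\theta$ is the first subtle cardinal, and for every uncountable successor cardinal $\kappa < \theta$ there exists a zero-dimensional Hausdorff space $X$ of size $\kappa$ with points $G_\delta$ such that $X^\omega$ is Lindel\"of.
\end{enumerate}
\end{maintheorem*}

The proof of (1) is short, and most of the article is devoted to (2). Its starting point is Krueger's construction of a strong Kurepa tree (\cite{krueger}). There a tree is forced together with a labelling of its nodes, the labelling induces a continuous map on the space of branches, and a careful choice of limit levels shows that the branches added on purpose are the only ones. We follow this plan with a different kind of labelling. Our labels are leaves of the tree itself, and they are read off at the place where a path departs from a generic branch. The argument that there are no unintended branches becomes the proof of the Lindel\"of property. As in \cite{krueger}, the underlying method of forcing trees by initial segments is that of Jech and Stewart (\cite{jech}, \cite{stewart}).

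\section{The Upper Bound}

We first prove part (1), which identifies the obstruction that the forcing has to respect. A regular uncountable cardinal $\theta$ is \emph{subtle} if for every club $C \subseteq \theta$ and every sequence $\langle B_\alpha : \alpha < \theta \rangle$ with $B_\alpha \subseteq \alpha$, there are $\alpha < \beta$ in $C$ with $B_\alpha = B_\beta \cap \alpha$. The notion is due to Jensen and Kunen. We use the following standard facts.

\begin{thm}[see \cite{baumgartner}]\label{subtle}
Let $\theta$ be subtle. Then $\theta$ is Mahlo and is subtle in $L$. If $C \subseteq \theta$ is club and $B_\alpha \subseteq V_\alpha$ for each inaccessible $\alpha < \theta$, then there are inaccessible $\alpha < \beta$ in $C$ such that $B_\alpha = B_\beta \cap V_\alpha$.
\end{thm}

\begin{thm}\label{upper}
If $\theta$ is subtle and $X$ is a Hausdorff Lindel\"of space with points $G_\delta$, then $|X| < \theta$.
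\end{thm}

\begin{proof}
Let $z \in X$. The set $X \setminus \{z\}$ is $F_\sigma$ and hence Lindel\"of. So it is covered by countably many open sets, each disjoint from a neighborhood of $z$. Thus we can fix open neighborhoods $U_{z,n}$ of $z$, for $n < \omega$, with $\bigcap_n \overline{U_{z,n}} = \{z\}$.

Suppose that $|X| \ge \theta$. Build an increasing continuous sequence $\langle X_\alpha : \alpha < \theta \rangle$ of subsets of $X$ of size less than $\theta$ such that:
\begin{enumerate}
\item[(a)] if countably many sets $U_{z,n}$ with $z \in X_\alpha$ do not cover $X$, then they do not cover $X_{\alpha+1}$;
\item[(b)] if $X_\alpha$ is not closed, then $X_{\alpha+1}$ contains a point $z_\alpha \in \overline{X_\alpha} \setminus X_\alpha$.
\end{enumerate}
If $\cf(\alpha) > \omega$, then $X_\alpha$ is not closed, by Arhangel'skii's closing-off argument. Indeed, otherwise it is Lindel\"of, so given $y \in X \setminus X_\alpha$ we can cover it by countably many sets $U_{z,n}$ which have $z \in X_\alpha$ and omit $y$. These points $z$ lie in a single $X_\beta$ with $\beta < \alpha$, contrary to (a).

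Enumerate $\bigcup_\alpha X_\alpha$ as $\langle x_\xi : \xi < \theta \rangle$, and let $C$ be a club of $\alpha$ with $X_\alpha = \{ x_\xi : \xi < \alpha \}$. For inaccessible $\alpha$ let $B_\alpha = \{ (\xi,n) \in \alpha \times \omega : x_\xi \in U_{z_\alpha,n} \}$. Take $\alpha < \beta$ as in Theorem \ref{subtle}. For every $n$,
$$
z_\alpha \in \overline{U_{z_\alpha,n} \cap X_\alpha} = \overline{U_{z_\beta,n} \cap X_\alpha} \subseteq \overline{U_{z_\beta,n}}.
$$
So $z_\alpha = z_\beta$. But $z_\alpha \in X_\beta$ and $z_\beta \notin X_\beta$.
\end{proof}

\section{The Main Ideas}

For each regular uncountable $\kappa$ in turn, we force a tree of height $\kappa$ with a well-ordered set of leaves, a set of generic branches, and a labelling of nodes by leaves. Given a leaf $x$ and a generic branch $b$, the label of the node at which $x$ departs from $b$ will be an earlier leaf, provided that the departure is high enough. Our space consists of the leaves and the infinite sequences $\langle b_0, b_1, \ldots \rangle$ of generic branches. A leaf is near such a sequence if it follows $b_0$ for a long time, the label at its departure follows $b_1$ for a long time, and so on for finitely many steps. Well-foundedness stops this from going on forever, which is why points are $G_\delta$. The space is an infinitely iterated resolution in the sense of Fedorchuk. A single resolution, replacing a point by a set of reals, is the basis of \cite{dow} and \cite{usuba}.

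At an inaccessible $\kappa$ we add $\kappa^+$ many branches. A model of size $\kappa$ misses most of them, and the missing ones supply the master conditions which preserve subtlety.

We need a productive strengthening of the Lindel\"of property. We express it by a game on filters, in the spirit of the filter games of \cite{holy}. Ordinals carry the order topology, and filters are proper. Relative to a filter on a set $D$, a statement holds \emph{almost everywhere} (a.e.) if it holds on a member of the filter. A set is \emph{null} if its complement is in the filter, and \emph{positive} otherwise. For $f : D \to Y$ we write $f \to y$ if $f \in U$ a.e.\ for each neighborhood $U$ of $y$. Composition of maps is denoted by juxtaposition.

\begin{definition}
Let $f : D \to Y$, where $Y$ is a space. In the game for $f$, Players I and II alternately choose countably complete filters $\mathcal F_0 \subseteq \mathcal F_1 \subseteq \cdots$ on $D$. Player II wins if $f$ converges to a point of $Y$ relative to $\bigcup_n \mathcal F_n$. The space $Y$ is \emph{tractable} if II has a winning strategy for every such $f$.
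\end{definition}

Player II can follow countably many strategies at once, including strategies which she adopts in the course of the play. She devotes infinitely many rounds to each, and treats all other moves as moves of I. In one move she can also make a function with countable range constant a.e., by adding a positive fiber to the filter.

\begin{lemma}\label{tractable}
\begin{enumerate}
\item Tractable spaces are Lindel\"of.
\item Countable spaces are tractable. Tractability is preserved by closed subspaces, finite sums, and countable products.
\item If $f$ is ordinal-valued, then II can arrange in one move that $f \le \gamma$ a.e.\ and $f \to \gamma$, where $\gamma$ either belongs to the range of $f$ or is a limit point of the range with uncountable cofinality.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If an open cover has no countable subcover, then the complements of its members generate a countably complete filter, no extension of which converges. (2) follows from the remarks above. (3) Add $\{ f \le \gamma \}$ to the filter, where $\gamma$ is least such that this set is positive. Unless $\gamma$ has uncountable cofinality, $f = \gamma$ a.e.\ by countable completeness.
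\end{proof}

In a generic extension, a ground model space is given the topology generated by its ground model open sets.

\begin{definition}
Let $\kappa$ be regular and uncountable. A space is \emph{$\kappa$-good} if it is zero-dimensional, has points $G_\delta$, and is tractable in every set-generic extension, including the trivial one, which adds no sequences of ordinals of length less than $\kappa$.
\end{definition}

Such spaces are Hausdorff. They are closed under closed subspaces, finite sums, and finite products, and they remain $\kappa$-good in the extensions just described. If $\kappa \le \lambda$, then $\kappa$-good spaces are $\lambda$-good.

\begin{definition}
A regular uncountable cardinal $\kappa$ is \emph{ready} if:
\begin{enumerate}
\item \textsf{GCH} holds, and $\Box_\kappa$ holds in case $\kappa$ is inaccessible;
\item for every regular $\mu < \kappa$ there is a $\kappa$-good space $W^\mu$ of size at most $\mu^+$ which maps continuously onto $\mu+1$.
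\end{enumerate}
\end{definition}

We can always take $W^\omega = \omega+1$. In Sections 4--6 we fix a ready $\kappa$ and force a space $W^\kappa$.

\section{The Single Step}

From now on \emph{good} means $\kappa$-good. If $\kappa$ is inaccessible, then \emph{small} means of size less than $\kappa$, and we let $\kappa^* = \kappa^+$. If $\kappa$ is a successor, then \emph{small} means of size at most $\kappa$, and we let $\kappa^* = 1$.

For inaccessible $\kappa$ fix a $\Box_\kappa$-sequence. So for each limit $\gamma < \kappa^+$ we have a club $C_\gamma \subseteq \gamma$ of order type at most $\kappa$, and $C_\eta = C_\gamma \cap \eta$ whenever $\eta$ is a limit point of $C_\gamma$. In either case let $C_\gamma = \emptyset$ if $\gamma < \kappa^*$ is zero or a successor. Write $o(\gamma) = \ot(C_\gamma)$, and note that $o(\gamma) < \kappa$ unless $\cf(\gamma) = \kappa$. For a set of ordinals $a$, let $a^*$ consist of $a$ and its limit points of uncountable cofinality, possibly including $\sup(a)$. Then $a^{**} = a^*$.

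\begin{definition}
A \emph{labelled tree} with top level $\delta < \kappa$ is a tuple $(T,F,\prec,H)$ such that:
\begin{enumerate}
\item $T$ is a hereditarily small tree of height $\delta+1$, in which distinct nodes may have the same predecessors;
\item $F$ is a set of maximal nodes of $T$, called \emph{leaves}, with a good topology for which $\h : F \to \delta+1$ is continuous and onto;
\item $\prec$ is a well-ordering of $F$, and $H : T \to F$ is a function.
\end{enumerate}
We write $z_\xi$ for the $\prec$-least leaf of height $\xi$.
\end{definition}

The next space is needed only for the chain condition. Given a labelled tree, let
$$
I(F) = \{ (\gamma,x) \in \kappa^* \times F : \h(x) = o(\gamma) \}.
$$
For $\eta < \kappa^*$ with $o(\eta) \le \delta$, define $\phi_\eta$ on $\{ (\gamma,x) \in I(F) : \gamma \le \eta \}$ by
$$
\phi_\eta(\gamma,x) =
\begin{cases}
x & \text{if $\gamma = \eta$ or $\gamma$ is a limit point of $C_\eta$,} \\
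z_{\ot(C_\eta \cap \gamma)} & \text{otherwise.}
\end{cases}
$$
In both cases $\phi_\eta(\gamma,x)$ has height $\ot(C_\eta \cap \gamma)$. Give $I(F)$ the coarsest topology which makes the first projection continuous and each $\phi_\eta$ continuous on its clopen domain.

\begin{lemma}\label{index}
If $a \subseteq \kappa^*$, $a = a^*$, and $o(\gamma) \le \delta$ for all $\gamma \in a$, then $J = I(F) \cap (a \times F)$ is good.
\end{lemma}

\begin{proof}
The space is zero-dimensional. It has points $G_\delta$ because $\phi_\gamma^{-1}\{x\} = \{ (\gamma,x) \}$ for $(\gamma,x) \in I(F)$. If $\gamma < \eta$, then by coherence there is a neighborhood of $\gamma$ over which $\phi_\eta$ is either equal to $\phi_\gamma$ or constant. So $f \to (\gamma,x)$ provided that the first coordinate of $f$ converges to $\gamma$ and $\phi_\gamma f \to x$.

Given $f : D \to J$ in a relevant extension, II makes the first coordinate converge to some $\gamma \in a$ by Lemma \ref{tractable}(3). She then makes $\phi_\gamma f$ converge to some $x \in F$. By the continuity of the height function, $\h(x) = o(\gamma)$, so $(\gamma,x) \in J$.
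\end{proof}

\begin{definition}
A \emph{condition} $p$ consists of:
\begin{enumerate}
\item a labelled tree $(T_p,F_p,\prec_p,H_p)$ with top level $\delta_p$;
\item a nonempty good space $A_p$, whose points are called \emph{threads}, and a bijection $b \mapsto p(b)$ from $A_p$ onto the set of nodes of height $\delta_p$ which are not in $F_p$;
\item a continuous map $\iota_p : A_p \to I(F_p)$.
\end{enumerate}
The first coordinate of $\iota_p(b)$ is the \emph{index} of $b$. We require that each thread is a pair $(\gamma,s)$, where $\gamma$ is its index and $s$ is hereditarily small.
\end{definition}

Let $a_p$ be the set of indices of threads of $p$. It is Lindel\"of, so $a_p^* = a_p$. Let $E_p$ be the topological sum of $F_p$, $A_p$, and one further point $\ast$. For a leaf $x$ let $[x]$ be the set of nodes less than or equal to $x$, and for a thread $b$ let $[b]$ be the set of nodes less than or equal to $p(b)$.

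\begin{definition}\label{order}
For conditions $p$ and $q$, let $q \le p$ if (1)--(4) below hold.
\begin{enumerate}
\item $T_p = T_q \res (\delta_p+1)$, $F_p = F_q \cap T_p$, $\prec_q$ end-extends $\prec_p$, and $H_p \subseteq H_q$.
\item $F_p$ and $A_p$ are subspaces of $F_q$ and $A_q$, $\iota_p \subseteq \iota_q$, and $p(b) \le_{T_q} q(b)$ for all $b \in A_p$.
\end{enumerate}
Given (1) and (2), define $\pi_p : E_q \to E_p$ and $S_p : E_q \to E_q$ as follows. If $x \in E_p$, then $\pi_p x = x$ and $S_p x = \ast$. Otherwise $\pi_p x$ is the unique $b \in A_p$ with $p(b) \in [x]$, and
$$
S_p x = H_q( \min([x] \setminus [b]) ),
$$
where $[x]$ and $[b]$ are computed in $q$.
\begin{enumerate}
\item[(3)] $\pi_p$ and $S_p$ are continuous.
\item[(4)] If $x \in E_q \setminus E_p$ then $\h(S_p x) \ge \delta_p$, and if $x \in F_q \setminus F_p$ then $S_p x \prec_q x$.
\end{enumerate}
\end{definition}

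If $q \le p$, then $E_p = S_p^{-1}\{\ast\}$ is clopen in $E_q$. By the proof of Lemma \ref{index}, $I(F_p)$ is a subspace of $I(F_q)$. The values $\pi_p x$ and $S_p x$ do not change when $q$ is extended. If $r \le q \le p$ and $x \in E_r$, then
\begin{equation}\label{rule}
\pi_p x = \pi_p \pi_q x, \qquad
S_p x =
\begin{cases}
S_q x & \text{if } \pi_q x \in A_p, \\
S_p \pi_q x & \text{otherwise.}
\end{cases}
\end{equation}
This is trivial for $x \in E_q$. For other $x$, in the first case $\pi_p x = \pi_q x$, and in the second case $x$ and $\pi_q x$ depart from $[\pi_p x]$ at the same node. By \eqref{rule}, requirements (3) and (4) pass to the pair $r$, $p$. So $\le$ is transitive.

\begin{definition}
If $\kappa$ is inaccessible, let $\q_\kappa$ be the poset of all conditions. If $\kappa$ is a successor, fix a large regular $\chi$ and $N \prec H(\chi)$ of size $\kappa$ which is closed under sequences of length less than $\kappa$ and has the poset of all conditions and the spaces $W^\mu$ as elements. Let $\q_\kappa$ consist of the conditions in $N$.
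\end{definition}

Each construction of conditions below uses fewer than $\kappa$ parameters. When $\kappa$ is a successor and the parameters are in $N$, the result can be chosen in $N$ by elementarity. We always make such a choice without further comment. There is a condition with one leaf and one thread, so $\q_\kappa$ is nonempty.

\begin{lemma}\label{onestep}
Let $p \in \q_\kappa$, let $b \in A_p$, and let $\gamma < \kappa^*$ be zero or a successor. Then there is $q \le p$ with $\delta_q = \delta_p+1$ and $A_q = A_p \cup \{c\}$, where $c$ is a new isolated thread of index $\gamma$ and $\pi_p c = b$.
\end{lemma}

\begin{proof}
Put a node $q(d)$ above $p(d)$ for each $d \in A_p$. Put two further nodes above $p(b)$, namely $q(c)$ and an isolated leaf which comes last in $\prec_q$. Label all new nodes by $z_{\delta_p}$, and let $\iota_q(c) = (\gamma,z_0)$.
\end{proof}

\begin{lemma}\label{cc}
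The poset $\q_\kappa$ has size at most $\kappa^+$ and is $\kappa^+$-c.c.
\end{lemma}

\begin{proof}
Only the chain condition for inaccessible $\kappa$ needs proof. Let $p_\gamma$ be given for each $\gamma < \kappa^+$ of cofinality $\kappa$. The set $a_{p_\gamma} \cap \gamma$ is bounded in $\gamma$, so the set $R_\gamma$ of threads of $p_\gamma$ with index less than $\gamma$ is clopen. By Fodor's lemma and \textsf{GCH}, find $\gamma < \gamma'$ such that $p = p_\gamma$ and $p' = p_{\gamma'}$ satisfy:
\begin{itemize}
\item they have the same labelled tree, and $a_p \subseteq \gamma'$;
\item the bijection $\sigma : A_p \to A_{p'}$ with $p'(\sigma b) = p(b)$ is a homeomorphism;
\item $R_\gamma = R_{\gamma'}$, and on this set $\sigma$ is the identity and $\iota_p = \iota_{p'}$.
\end{itemize}
Then $A_p \cap A_{p'} = R_\gamma$. Let $A_q$ be the sum of $A_p$ and $A_{p'} \setminus R_\gamma$, and let $\iota_q = \iota_p \cup \iota_{p'}$. Add one level, containing a node for each thread and one isolated leaf which comes last in $\prec_q$. Label all new nodes by $z_{\delta_p}$. Both $A_p$ and $A_{p'}$ are clopen subspaces of $A_q$, and on the remaining threads the projections onto them are given by $\sigma^{-1}$ and $\sigma$. So $q \le p, p'$.
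\end{proof}

\section{Limit Levels}

A \emph{system} is a nonempty directed set $\D \subseteq \q_\kappa$ such that $\delta = \sup \{ \delta_p : p \in \D \}$ is not attained. We write $T$, $F$, $\prec$, $H$, $A$, $\iota$, $E$, and $a$ for the unions of the corresponding objects over $p \in \D$. For $b \in A$, $[b]$ now denotes the cofinal branch of $T$ determined by $b$. The system is \emph{bounded} if $|\D| < \kappa$ and $o(\gamma) \le \delta$ for all $\gamma \in a^*$.

\begin{lemma}\label{bounded}
Suppose that $a' \subseteq \kappa^*$ is closed under suprema of $\omega$-sequences and $o(\eta) \le \delta$ for all $\eta \in a'$. Then $o(\gamma) \le \delta$ for all $\gamma \in (a')^* \cap \kappa^*$.
\end{lemma}

\begin{proof}
If $\gamma$ is a limit point of $a'$ of uncountable cofinality, then cofinally many limit points $\eta$ of $C_\gamma$ are in $a'$. For these, $\ot(C_\gamma \cap \eta) = o(\eta) \le \delta$.
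\end{proof}

\begin{definition}
Let $\D$ be a system and let $\Sigma$ be a nonempty set disjoint from $E$. Suppose that each $x \in \Sigma$ is assigned a cofinal branch $[x]$ of $T$ and a point $x^+ \in \Sigma$. For $x \in \Sigma$ and $p \in \D$, let $\pi_p x$ be the unique $b \in A_p$ with $p(b) \in [x]$, and let
$$
S_p x =
\begin{cases}
x^+ & \text{if } [x] = [b], \\
H(\min([x] \setminus [b])) & \text{otherwise.}
\end{cases}
$$
A \emph{cap} for $\D$ consists of such data and a zero-dimensional topology with points $G_\delta$ on $\Omega = E \cup \Sigma$ such that for all $p \in \D$, $E_p$ is a subspace of $\Omega$ and the maps $\pi_p : \Omega \to E_p$ and $S_p : \Omega \to \Omega$ are continuous.

The cap is \emph{terminating} if from each $x \in \Sigma$, finitely many applications of $y \mapsto y^+$ lead to a point whose branch is not $[b]$ for any $b \in A$.
\end{definition}

The identities \eqref{rule} hold on all of $\Omega$, for the same reason as before. If $x \notin E_p$, then $S_p x$ is either in $\Sigma$ or is a leaf of height at least $\delta_p$. The first alternative holds exactly when $x \in \Sigma$ and $[x] = [\pi_p x]$. In a cap, the sets $\{\ast\} = \pi_p^{-1}\{\ast\}$ and $E_p = S_p^{-1}\{\ast\}$ are clopen. Hence $F$ and $A$ are open, and $F \cup \Sigma$ and $A \cup \Sigma$ are closed.

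\begin{lemma}\label{lower}
Let $\D$ be a bounded system with a small good terminating cap $\Omega$. Then $\D$ has a lower bound $q$ with $\delta_q = \delta$ and $a_q = a^*$. Moreover, there is a continuous map $\psi : E_q \to \Omega$ which is the identity on $E$ and satisfies $[x] \cap T = [\psi x]$ for all $x \ne \ast$.
\end{lemma}

\begin{proof}
Let $F_q$ be the subspace $F \cup \Sigma$ of $\Omega$, and place each $x \in \Sigma$ on level $\delta$ above $[x]$. The height function is continuous because each $F_p$ is clopen. Let $\prec_q$ put $\Sigma$ after $F$, in such a way that the number of steps needed for termination is nondecreasing.

Let $J = I(F_q) \cap (a^* \times F_q)$, which is small and is good by Lemma \ref{index}. Define
$$
A_q = \{ (b,\iota(b)) : b \in A \} \cup (\Sigma \times J).
$$
Since $A$ is open and $\iota$ is continuous on it, $A_q$ is closed in $(A \cup \Sigma) \times J$, and so is good. Identify $(b,\iota(b))$ with $b$, and rename the new threads and nodes so that they have the required form. Let $\iota_q$ be the second projection. Let $\psi$ be the first projection on $A_q$ and the inclusion on $F_q \cup \{\ast\}$. For each $x \in A_q$ put a new node $q(x)$ above $[\psi x]$. If $\psi x \in \Sigma$, then label the top node of $[x]$ by $(\psi x)^+$. Label the other new nodes arbitrarily.

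For $p \in \D$, the maps of Definition \ref{order} on $E_q$ are now $\pi_p \psi$ and $S_p \psi$, which are continuous. If $x \in \Sigma$, then either $S_p x \in F$, or $S_p x = x^+$ needs fewer steps for termination than $x$ does. In both cases $S_p x \prec_q x$. The remaining requirements for $q \le p$ are immediate.
\end{proof}

In order to produce terminating caps, we build an auxiliary branch along with a descending sequence of conditions.

\begin{definition}\label{guided}
Let $\mu < \kappa$ be regular, let $W = W^\mu$, and let $e : W \to \mu+1$ be a continuous surjection. A \emph{guided chain} of length $i \le \mu$ consists of a descending sequence $\langle p_j : j < i \rangle$ in $\q_\kappa$, threads $c_j \in A_j \setminus \bigcup_{k<j} A_k$, and a map $g : \bigcup_{j<i} E_j \to W$ which is continuous on each $E_j$. Here a subscript $j$ abbreviates $p_j$. Writing $\ell(x) = e(g(x))$, we require for all $j < i$ and all $x \in \bigcup_{k<i} E_k$:
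\begin{enumerate}
\item[(a)] $\ell(x) > j$ if and only if $\pi_j x = c_j$, and $\ell(x) \le j+1$ if $x \in E_j$;
\item[(b)] if $\pi_j x \ne c_j$, then $g(x) = g(\pi_j x)$;
\item[(c)] if $j$ is a limit ordinal and $x \in E_j$, then $\langle \pi_k x : k < j \rangle$ is either eventually constant or equal to $\langle c_k : k < j \rangle$.
\end{enumerate}
\end{definition}

By (a), $\pi_k c_j = c_k$ for $k \le j$. If $i$ is a limit ordinal, then the chain is a system, and the nodes $p_j(c_j)$ determine a cofinal branch $c$ of $T$. This branch is not $[b]$ for any $b \in A$, and $\ell(x) < i$ for all $x \in E$.

\begin{definition}
We define two kinds of \emph{word spaces} $\Omega = E \cup \Sigma$.
\begin{enumerate}
\item \emph{Infinite words.} Here $\D$ is any system, and $\Sigma$ is a nonempty subset of ${}^{\omega}A$ which is closed under deleting the first letter. We let $g$ be a constant map on $E$.
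\item \emph{Finite words.} Here $\D$ is a guided chain of limit length $i$, and $\Sigma$ consists of all $\langle b_0,\ldots,b_{n-1},w \rangle$ with $n < \omega$, $b_k \in A$, $w \in W$, and $e(w) = i$.
\end{enumerate}
If $x \in \Sigma$ has first letter $b \in A$, let $[x] = [b]$, let $g(x) = g(b)$, and obtain $x^+$ by deleting the first letter. If $x = \langle w \rangle$, let $[x] = c$, $g(x) = w$, and $x^+ = x$. Give $\Omega$ the coarsest topology making all of the maps
$$
\pi_q S_{r_1} \cdots S_{r_m} \quad \text{and} \quad g S_{r_1} \cdots S_{r_m} \qquad (m < \omega, \ q, r_1, \ldots, r_m \in \D)
$$
continuous. We call these the \emph{generating maps}.
\end{definition}

For finite words, (a) and (b) of Definition \ref{guided} hold for all $x \in \Omega$. The conclusion of (c) holds for all $x \in \Omega$ and all limit $j \le i$. For $j < i$ this follows by applying (c) to $\pi_j x$, and for $j = i$ it is clear.

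\begin{lemma}\label{wordcap}
Every word space is a cap. A space of finite words is small and terminating.
\end{lemma}

\begin{proof}
The second statement is clear. A word space is zero-dimensional, and each $\pi_p$ and $S_p$ is continuous. Since $\D$ is directed, the generating maps are continuous on $E_p$ in its original topology. As $\pi_p$ is the identity on $E_p$, it follows that $E_p$ is a subspace. It is clopen, so its points are $G_\delta$ in $\Omega$.

Let $x \in \Sigma$, and for each letter $b_k \in A$ of $x$ choose $r_k \in \D$ with $b_k \in A_{r_k}$. For $y \in \Omega$ let $y_0 = y$ and $y_{k+1} = S_{r_k} y_k$. Let $Z$ be the set of $y$ such that $\pi_{r_k} y_k = b_k$ for all these $k$, and in addition $g(y_n) = w$ if $x = \langle b_0,\ldots,b_{n-1},w \rangle$. Then $Z$ is a $G_\delta$ set containing $x$.

Consider $y \in Z$. If $x$ is finite, then $g(y_n) = w$ implies $y_n = \langle w \rangle$, and hence $y_0,\ldots,y_n \in \Sigma$. If $x$ is infinite, then again every $y_k$ is in $\Sigma$. For otherwise the sequence enters $F \cup \{\ast\}$ and then descends in $\prec$ until it reaches $\ast$, whereas $\pi_{r_k} \ast \ne b_k$. Finally, $y_{k+1} \in \Sigma$ implies that $y_k$ is $b_k$ followed by $y_{k+1}$. So $y = x$.
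\end{proof}

Fix a word space $\Omega$ and a filter on a set $D$. We say that $f : D \to \Omega$ \emph{approaches} $p \in \D$ if $f \notin E_p$ a.e., and for each $q \le p$ in $\D$, $\pi_q f \in A_p$ a.e. We say that $f$ is \emph{unbounded} if $f \notin E_q$ a.e.\ for each $q \in \D$. Both properties persist when the filter is extended.

\begin{lemma}\label{converge}
\begin{enumerate}
\item If $f$ approaches $p$, then $S_p f$ is unbounded.
\item Let $x \in \Sigma$ and let $f_0 = f$. Suppose that for each letter $b_k \in A$ of $x$ we have $r_k \in \D$ such that $f_k$ approaches $r_k$, $\pi_{r_k} f_k \to b_k$, and $f_{k+1} = S_{r_k} f_k$. If $x = \langle b_0,\ldots,b_{n-1},w \rangle$, suppose also that $g f_n \to w$. Then $f \to x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given $q$, take $r \le p,q$ in $\D$ with $\delta_r > \delta_q$. Almost everywhere $\pi_r f \in A_p$ and $f \notin E_p$, so $f \notin E_r$. Then $S_p f = S_r f$ is in $\Sigma$ or is a leaf of height at least $\delta_r$.

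(2) We show that $\varphi f \to \varphi x$ for each generating map $\varphi$. The proof is by induction on the number $m$ of factors $S_r$ in $\varphi$, simultaneously for all $f$ and $x$ satisfying the hypothesis.

Let $m = 0$. If $x = \langle w \rangle$, then $gf \to w$, so for each $j < i$ we have $\ell f > j$ and hence $\pi_j f = c_j$ a.e. Otherwise, given $q$, choose $r \le q, r_0$ in $\D$ with $r \ne r_0$. Almost everywhere $\pi_r f = \pi_{r_0} f \in A_{r_0}$, so $\pi_r f \to b_0$. Also $\pi_q f = \pi_q \pi_r f$, and $g f = g \pi_r f$ a.e.\ by Definition \ref{guided}(b) or because $g$ is constant. These functions converge to $\pi_q x$ and $g(x)$.

Now let $\varphi = \varphi' S_r$. Suppose first that the first letter of $x$ is a thread $b_0 \in A_r$. Choose $q \le r, r_0$ in $\D$. By the case $m = 0$, $\pi_q f \in A_r \cap A_{r_0}$ a.e. So $S_r f = S_q f = f_1$ a.e.\ by \eqref{rule}. As $S_r x = x^+$, the inductive hypothesis for $f_1$ and $x^+$ applies. In the remaining case $[x] \ne [\pi_r x]$, so there is $q \le r$ in $\D$ with $\pi_q x \notin A_r$. Then $\pi_q f \notin A_r$ a.e. So $S_r f$ is a.e.\ equal to $S_r \pi_q f$, which converges to $S_r \pi_q x = S_r x$. Now apply the continuous map $\varphi'$.
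\end{proof}

\begin{lemma}\label{finitegood}
Every space of finite words is good.
\end{lemma}

\begin{proof}
Let $x \in \Omega$. By \eqref{rule}, the function $j \mapsto \pi_j x$ on $[\ell(x),i)$ takes each of its values on an interval. Let $K(x)$ be the set of left endpoints of these intervals. Then $K(x)$ is finite. For otherwise let $j \le i$ be the supremum of its first $\omega$ elements. The sequence $\langle \pi_k x : k < j \rangle$ is not eventually constant, and $\pi_k x \ne c_k$ for $k \ge \ell(x)$. This contradicts Definition \ref{guided}(c).

Call $y \ne \ast$ a \emph{child} of $x$ if $y = S_j x$ for some $j \in [\ell(x),i)$. Since $S_j x$ is determined by $x$ and $\pi_j x$, each point has finitely many children. A child of a word is a shorter word or a leaf, a child of a thread is a leaf, and a child of a leaf is a $\prec$-smaller leaf. By K\"onig's lemma, the chains of successive children starting at $x$ have a finite maximal length $d(x)$.

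Work in an extension with no new sequences of length less than $\kappa$, and let $f_0 = f : D \to \Omega$. Player II first makes $d f$ constant a.e. Given $f_k$, she applies Lemma \ref{tractable}(3) to $\ell f_k$. If the limit is $i$, then she adopts a strategy making $g f_k$ converge, and the recursion stops. The limit $w$ of $g f_k$ will satisfy $e(w) = i$.

Otherwise she makes $|K(f_k)|$ constant a.e., and applies Lemma \ref{tractable}(3) to each term in the increasing enumeration of $K(f_k)$. Let $j < i$ bound those limits which are less than $i$. Then $\ell f_k \le j$ a.e., and for each $j' \in [j,i)$ we have $\pi_{j'} f_k = \pi_j f_k$ a.e. If $\{ f_k \in E_j \}$ is positive, then $k = 0$ by Lemma \ref{converge}(1), and she wins using the tractability of $E_j$. If not, then $f_k$ approaches $p_j$. She adopts a strategy making $\pi_j f_k$ converge to some $b_k \in A_j$, and lets $f_{k+1} = S_j f_k$.

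Since $d f_{k+1} < d f_k$ a.e., the recursion stops at some $n$. By Lemma \ref{converge}(2), $f$ converges to $\langle b_0,\ldots,b_{n-1},w \rangle$ relative to the final filter.
\end{proof}

We can now describe how guided chains are built. Fix $w_j \in W$ with $e(w_j) = j$ for each $j \le \mu$.

\emph{First stage.} Obtain $p_0$ and $c_0$ by applying Lemma \ref{onestep} to any condition. Let $g(c_0) = w_1$, and let $g(x) = w_0$ for all other $x \in E_0$.

\emph{Successor stage.} Given any $p_j' \le p_j$, obtain $p_{j+1}$ and $c_{j+1}$ by applying Lemma \ref{onestep} to $p_j'$ and $c_j$. Let $g(c_{j+1}) = w_{j+2}$, and let $g(x) = g(\pi_j x)$ for all other $x \in E_{j+1}$. At these two kinds of stages, the index of the new thread can be any non-limit ordinal below $\kappa^*$.

\emph{Limit stage.} Suppose that the chain has limit length $i \le \mu$ and is bounded. Apply Lemma \ref{lower} to its space of finite words. Add an isolated thread $c_i$ of index $0$, whose node lies on the top level above the branch $c$ and is labelled arbitrarily. The result $p_i$ is still a lower bound, since $\pi_j$ and $S_j$ take the same values at $c_i$ as at $\langle w_i \rangle$. If $i < \mu$, let $g(c_i) = w_{i+1}$, and let $g(x) = g(\psi x)$ for all other $x \in E_i$.

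In each case $g$ is continuous, and (a)--(c) of Definition \ref{guided} are inherited through $\pi_j$ or $\psi$. At a limit stage the set of indices of $p_i$ is $a^* \cup \{0\}$, and
\begin{equation}\label{top}
\text{every top node of $p_i$ lies above $c$ or above $[b]$ for some } b \in \textstyle\bigcup_{j<i} A_j.
\end{equation}

\begin{proposition}\label{closure}
For each $\epsilon < \kappa$, the set of $q$ with $\delta_q \ge \epsilon$ is dense in $\q_\kappa$. For each regular $\mu < \kappa$, $\q_\kappa$ is $(\mu+1)$-strategically closed. Hence $\q_\kappa$ adds no sequences of ordinals of length less than $\kappa$.
\end{proposition}

\begin{proof}
We show by induction on $\epsilon$ that each $p$ has an extension $q$ with $\delta_q \ge \epsilon$ and $a_q \subseteq a_p \cup \{0\}$. Lemma \ref{onestep} handles successors. For limit $\epsilon$, use the inductive hypothesis to build a guided chain of length $\cf(\epsilon)$ below $p$ whose heights have supremum at least $\epsilon$, introducing no index other than $0$. Since $a_p^* = a_p$, the chain is bounded at every limit stage, including the last.

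For strategic closure, the player who moves at even and limit stages makes her conditions $p_j$ form a guided chain. She takes $p_j'$ below her opponent's reply to $p_j$, and so high that $o(\eta) \le \delta_{p_j'}$ for all $\eta$ in the ordinal closure $\overline{a_j}$ of $a_j$. This is possible because $|\overline{a_j}| < \kappa$ and no member of $\overline{a_j}$ has cofinality $\kappa$.

It remains to see that the chain is bounded at each limit $i \le \mu$. If $\cf(i) = \omega$, then $a^* = a$, since $a_j^* = a_j$ for all $j < i$. If $\cf(i) > \omega$, apply Lemma \ref{bounded} to $\bigcup_{j<i} \overline{a_j}$.
\end{proof}

\section{The Generic Space}

Let $G$ be a generic filter on $\q_\kappa$. Then $G$ is a system with $\delta = \kappa$. Fix $\gamma < \kappa^*$ which is either $0$ or of cofinality $\kappa$. Call a thread \emph{high} if its index is at least $\gamma$, and \emph{low} otherwise. The high threads form a clopen subset of each $A_p$, and by density some exist. Let $\Sigma^\gamma$ be the set of infinite words with infinitely many high letters, and let $\Omega^\gamma = E \cup \Sigma^\gamma$ be the resulting word space.

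Consider a nonempty finite sequence $\vec r = \langle r_0,\ldots,r_n \rangle$ from $G$ and $\alpha < \kappa$. For $x \in \Omega^\gamma$ write $x_0 = x$ and $x_{k+1} = S_{r_k} x_k$. Let $U(\vec r,\alpha)$ be the set of $x$ such that:
\begin{itemize}
\item $\pi_{r_k} x_k$ is a low thread for each $k < n$;
\item $x_n \ne \ast$, and $[x_n]$ contains the node of height $\alpha$ on $[b]$ for some high $b \in A_{r_n}$.
\end{itemize}
These sets decrease as $\alpha$ increases. There are at most $\kappa$ many of them. This is clear if $\kappa$ is a successor. If $\kappa$ is inaccessible, then $U(\vec r,\alpha)$ is determined by the ordinals $\delta_{r_k}$, the sets of low threads of the $r_k$, and a subset of level $\alpha$ of $T$. There are only $\kappa$ many possibilities for these.

The next lemma is our version of \cite[Proposition 6.12]{krueger}, which says that all cofinal branches are generic ones.

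\begin{lemma}\label{seal}
In $V[G]$, let $u$ assign an ordinal $u(\vec r) < \kappa$ to each $\vec r$. Then $\Omega^\gamma$ is covered by countably many sets of the form $E_p$ with $p \in G$ or of the form $U(\vec r,u(\vec r))$.
\end{lemma}

\begin{proof}
We argue by density, using a name $\dot u$ for $u$. Below a given condition, build a guided chain $\langle p_m : m < \omega \rangle$ in which every $c_m$ is high. Choose $p_m'$ so that it decides $\dot u(\vec r)$ for the countably many finite sequences $\vec r$ from $\{ p_0,\ldots,p_m \}$, and so that $\delta_{p_m'}$ exceeds all of the decided values. Thus the branch $c$ agrees with $[c_m]$ beyond these values. A chain of length $\omega$ is bounded, so the limit stage gives a condition $p_\omega$. Assume that $p_\omega \in G$. We show that $\Omega^\gamma$ is covered by $E' = \bigcup_m E_{p_m}$ and the sets $U(\vec r,u(\vec r))$ for $\vec r$ from $\{ p_m : m < \omega \}$.

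Let $x_0 = x \notin E'$. Suppose that $x_k \notin E'$ is defined. By \eqref{top}, the part of $[x_k]$ below level $\delta_{p_\omega}$ is either $c$ or an initial part of $[b]$ for some $b \in \bigcup_m A_{p_m}$. We stop if it is $c$ or if $b$ is high. Otherwise choose $m$ with $b \in A_{p_m}$, and let $r_k = p_m$ and $x_{k+1} = S_{r_k} x_k$. By \eqref{rule}, $x_{k+1} = S_{p_l} x_k$ for all $l \ge m$. So $x_{k+1}$ is a word or a leaf of height at least $\delta_{p_\omega}$, and hence is not in $E'$.

This process stops. For if it did not, then either some $x_k$ would be a leaf and we would get an infinite $\prec$-descending sequence, or $x$ would be a word with only low letters.

Suppose that it stops at $n$. Choose $m$ so large that $r_0,\ldots,r_{n-1}$ are among $p_0,\ldots,p_m$, and so that $b \in A_{p_m}$ if we stopped at a high thread $b$. Let $r_n = p_m$. Then $x \in U(\vec r,u(\vec r))$, as witnessed by $b$ or by $c_m$.
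\end{proof}

\begin{thm}\label{generic}
In $V[G]$, the space $\Omega^\gamma$ is $\kappa^+$-good.
\end{thm}

\begin{proof}
By Lemma \ref{wordcap}, it suffices to prove tractability in an arbitrary generic extension of $V[G]$ with no new $\kappa$-sequences of ordinals. Each $E_p$ is tractable there.

\textbf{Claim:} Suppose that $f_0 : D \to \Omega^\gamma$ is unbounded relative to a countably complete filter. Then there are $r_0,\ldots,r_n \in G$ and a countably complete extension of the filter such that, letting $f_{k+1} = S_{r_k} f_k$, each $f_k$ with $k \le n$ approaches $r_k$, and $\pi_{r_n} f_n$ is high a.e.

\emph{Proof:} There is some $\vec r$ such that $f_0^{-1} U(\vec r,\alpha)$ is positive for all $\alpha < \kappa$. Otherwise, let $u(\vec r)$ be the least $\alpha$ for which this set is null. There are at most $\kappa$ many sets $U(\vec r,\alpha)$, so the collection of those with null preimage is in $V[G]$. Therefore $u \in V[G]$. By Lemma \ref{seal}, $D$ is a countable union of null sets, which is impossible.

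Add the decreasing sequence of sets $f_0^{-1} U(\vec r,\alpha)$ to the filter. The result is countably complete because $\cf(\kappa) > \omega$. Let $q \le r_0,\ldots,r_n$ be in $G$ and let $x \in U(\vec r,\delta_q)$. Then $\pi_q x_n$ is a high thread of $r_n$. For $k < n$ we have $x_k \notin E_{r_k}$ and $\pi_q x_k \in A_{r_k}$. For otherwise $x_{k+1}$, and hence $x_n$, would lie in $F_q \cup \{\ast\}$ by \eqref{rule}. So $f_k$ approaches $r_k$ for all $k < n$. Finally, $f_n$ is unbounded by hypothesis or by Lemma \ref{converge}(1), so $f_n$ approaches $r_n$. This proves the claim.

Now let $f : D \to \Omega^\gamma$. If some $\{ f \in E_p \}$ is positive after the first move, then II wins using the tractability of $E_p$. Otherwise she applies the claim to $f_0 = f$. She then applies it to $f_{n+1}$, which is unbounded by Lemma \ref{converge}(1), and continues in this way $\omega$ many times. This defines $r_k$ and $f_k$ for all $k < \omega$. In the intervening rounds she makes each $\pi_{r_k} f_k$ converge to some $b_k \in A_{r_k}$. Infinitely many $b_k$ are high, and $f \to \langle b_k : k < \omega \rangle$ by Lemma \ref{converge}(2).
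\end{proof}

\begin{corollary}\label{next}
In $V[G]$ there is a $\kappa^+$-good space $W^\kappa$ of size at most $\kappa^+$ which maps continuously onto $\kappa+1$. If $\kappa$ is a successor, then $|W^\kappa| = \kappa$.
\end{corollary}

\begin{proof}
Let $W^\kappa$ be the closed subspace $F \cup \Sigma^0$ of $\Omega^0$. Send each leaf to its height and each word to $\kappa$. The size is computed from \textsf{GCH}, using that $|F| = \kappa$, that $|A| \le \kappa^+$, and that $|A| \le \kappa$ in the successor case.
\end{proof}

\section{The Forcing Iteration}

Assume $V = L$, so that \textsf{GCH} holds and $\Box_\kappa$ holds for all $\kappa$ (\cite{jensen}). Let $\theta$ be subtle. We define an Easton support iteration $\langle \p_\kappa, \dot \q_\lambda : \kappa \le \theta, \ \lambda < \theta \rangle$ which forces with $\q_\kappa$ at each regular uncountable $\kappa < \theta$ and is trivial elsewhere. We choose names so that $\p_\beta \subseteq V_\beta$ for inaccessible $\beta$. The next lemma, proved by induction along with the definition, shows that $\dot \q_\kappa$ is always defined. For the standard facts about such iterations, see \cite{cummings}.

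\begin{lemma}\label{iteration}
For each regular uncountable $\kappa \le \theta$, $\p_\kappa$ preserves cofinalities and \textsf{GCH} and forces that $\kappa$ is ready. For regular $\mu < \kappa$, the quotient $\p_\kappa / \p_{\mu+1}$ adds no $\mu$-sequences of ordinals.
\end{lemma}

\begin{proof}
Let $\mu < \kappa$ be regular. By Proposition \ref{closure}, the quotient is an Easton support iteration of $(\mu+1)$-strategically closed posets beginning above $\mu$, so it is $(\mu+1)$-strategically closed. By \textsf{GCH} and Lemma \ref{cc}, $\p_\mu$ has a dense subset of size at most $\mu$, and $\p_{\mu+1}$ is $\mu^+$-c.c.\ with a dense subset of size at most $\mu^+$. The preservation of cofinalities and \textsf{GCH} follows in the usual way. In particular, the ground model square sequences remain square sequences. For uncountable $\mu$, the space $W^\mu$ of Corollary \ref{next} remains $\mu^+$-good, and hence is $\kappa$-good.
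\end{proof}

\begin{proposition}\label{preserve}
The forcing $\p_\theta$ forces that $\theta$ is subtle.
\end{proposition}

\begin{proof}
Since $\theta$ is Mahlo, $\p_\theta$ is $\theta$-c.c. So it suffices to consider a ground model club $C$. Let $s \in \p_\theta$ force that $\dot B_\alpha \subseteq \alpha$ for all $\alpha < \theta$. For each inaccessible $\alpha < \theta$, use Lemma \ref{iteration} to choose $s_\alpha \le s$ and a $\p_{\alpha+1}$-name $\tau_\alpha$ such that $s_\alpha$ forces $\dot B_\alpha = \tau_\alpha$.

Fix a large regular $\chi$. Choose $M_\alpha \prec H(\chi)$ of size $\alpha$ which includes $V_\alpha$, is closed under sequences of length less than $\alpha$, and contains the following as distinguished elements: $\alpha$, the chosen $\Box_\alpha$-sequence, $\p_\alpha$, $\dot \q_\alpha$, $\tau_\alpha$, and $s_\alpha \res (\alpha+1)$. Choose a bijection from $M_\alpha$ onto $V_\alpha$ which sends each $x \in V_\alpha$ to $(0,x)$, and use it to code the elementary diagram of $M_\alpha$ as a subset of $V_\alpha$. By Theorem \ref{subtle}, there are inaccessible $\alpha < \beta$ in $C$ such that $s_\alpha \in \p_\beta$ and the two diagrams cohere. This gives an elementary embedding $j : M_\alpha \to M_\beta$ which is the identity on $V_\alpha$ and respects the distinguished elements.

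Let $G_\beta$ be generic on $\p_\beta$ with $s_\alpha \in G_\beta$. Let $G_\alpha$ and $G$ be the induced generic filters on $\p_\alpha$ and $\q_\alpha$. Note that $s_\beta \res \beta = j(s_\alpha \res \alpha) = s_\alpha \res \alpha$ is in $G_\beta$. As $j$ fixes $\p_\alpha$ pointwise, it lifts to
$$
j : M = M_\alpha[G_\alpha] \to M_\beta[G_\beta].
$$
The model $M$ includes $H(\alpha)^{V[G_\alpha]}$, and $j$ is the identity on this set, because each of its members has a name in $V_\alpha$. The ordinal $\gamma = M \cap \alpha^+ = M_\alpha \cap \alpha^+$ has cofinality $\alpha$. By Lemma \ref{cc}, every maximal antichain of $\q_\alpha$ in $M$ is a subset of $M$. So $G \cap M$ is $M$-generic.

\textbf{Claim:} In $V[G_\beta]$, the set $\D = j[G \cap M]$ has a lower bound in $\q_\beta$.

\emph{Proof:} For $p \in G \cap M$, the condition $j(p)$ is obtained from $p$ by replacing each index $\eta$ with $j(\eta)$. So $\D$ is a system of size $\alpha$ with $\delta = \alpha$, and it has the same tree, leaves, and labelling as $G$. A thread of $G$ belongs to $M$ if and only if its index is less than $\gamma$. By genericity, each such thread belongs to a condition in $G \cap M$. Identifying $b$ with $j(b)$, the threads of $\D$ are therefore exactly the low threads of $G$.

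Let $\Omega$ be obtained from $\Omega^\gamma$ by removing the open set of high threads. All words are kept. By Theorem \ref{generic} and Lemma \ref{iteration}, $\Omega$ is $\beta$-good in $V[G_\beta]$, and its size is at most $\alpha^+ < \beta$. It is closed under $\pi_p$ and $S_p$ for $p \in G \cap M$, so it is a cap for $\D$. It is terminating because every word in $\Sigma^\gamma$ has a high letter.

Finally, $\D$ is bounded. Its indices lie in $a' = \{ j(\eta) : \eta < \gamma, \ \cf(\eta) < \alpha \}$. This set is closed under suprema of $\omega$-sequences, since $\cf(\gamma) > \omega$ and $j$ is continuous at ordinals of countable cofinality. For $\eta$ as in the definition of $a'$, the $\Box_\beta$-sequence at $j(\eta)$ has order type $j(o(\eta)) = o(\eta) < \alpha$. So Lemma \ref{bounded} applies, and the claim follows from Lemma \ref{lower}.

Let $q$ be a lower bound of $\D$. It extends $s_\beta(\beta)^{G_\beta} = j(s_\alpha(\alpha)^{G_\alpha})$. So we can extend $G_\beta$ to a generic filter $G_\theta$ on $\p_\theta$ which contains $s_\beta$ and whose stage $\beta$ filter contains $q$. For each $\xi < \alpha$, some $p \in G \cap M$ decides over $V[G_\alpha]$ whether $\xi \in \tau_\alpha$. Then $j(p)$ decides whether $\xi \in \tau_\beta$ in the same way. Hence $B_\alpha = B_\beta \cap \alpha$ in $V[G_\theta]$. Since $s \in G_\theta$, no condition forces a counterexample to subtlety.
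\end{proof}

\section{The Main Theorem}

It remains only to assemble the pieces.

\begin{proof}[Proof of the Main Theorem]
Part (1) is Theorem \ref{upper}. For part (2), force with $\p_\theta$. Cofinalities and \textsf{GCH} are preserved by Lemma \ref{iteration}, and $\theta$ remains subtle by Proposition \ref{preserve}.

Let $\kappa < \theta$ be an uncountable successor cardinal. By Corollary \ref{next} and Lemma \ref{iteration}, in the final model $X = W^\kappa$ is a tractable zero-dimensional Hausdorff space of size $\kappa$ with points $G_\delta$. By Lemma \ref{tractable}, $X^\omega$ is Lindel\"of. The sizes of these spaces are cofinal in $\theta$, so by part (1) no cardinal below $\theta$ is subtle.
\end{proof}

Since a subtle cardinal is subtle in $L$, we obtain the following.

\begin{corollary}
If the existence of a subtle cardinal is consistent, then it is consistent with \textsf{GCH} that the first subtle cardinal exists and is the supremum of the sizes of the Hausdorff Lindel\"of spaces with points $G_\delta$, as well as of the regular ones.
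\end{corollary}

\section{Remarks and Open Problems}

Every measurable cardinal is a limit of subtle cardinals. So if there is a measurable cardinal, then Theorem \ref{upper} and the examples of Juh\'asz show that the optimal bounds for $T_1$ spaces and for Hausdorff spaces are different.

Every subtle cardinal is a limit of weakly compact cardinals. In our model, therefore, there are regular Lindel\"of spaces with points $G_\delta$ above many weakly compact cardinals, although by Shelah's theorem none has weakly compact size. At an inaccessible $\kappa$ our forcing produces a space of size $\kappa^+$, so it does not settle the following.

\begin{question}
Is it consistent that a subtle cardinal exists and that every cardinal below the first one which is not weakly compact is the size of a regular Lindel\"of space with points $G_\delta$?
\end{question}

The poset $\q_\kappa$ resembles the forcing for adding a morass, which suggests that the forcing may be avoidable.

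\begin{question}
Assume $V = L$ and let $\theta$ be the first subtle cardinal. Are the sizes of the regular Lindel\"of spaces with points $G_\delta$ cofinal in $\theta$?
\end{question}

\end{document}
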